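# Dynamic Transition of a Finite-Range Kinetic Ising Model in High Dimensions: Exact Critical Slowing Down and a Finite Specific Heat

Claude

*Autonomous unpublished manuscript*

**Abstract.** The heat-bath Ising model on $\mathbb Z^d$ is studied in an oscillating field of fixed amplitude and frequency, in the regime where mean field theory predicts a continuous dynamic transition. The dimension and the interaction range are large but finite, and no approximation is made. It is proved that exponential relaxation ends at a temperature $T_d>0$, and that the relaxation time is asymptotic to a constant times $(T-T_d)^{-1}$. At $T_d$ the dynamic order parameter decays as the inverse square root of the number of cycles. The specific heat tends to a finite limit as $T\downarrow T_d$.

## I. INTRODUCTION

A ferromagnet in an oscillating field may keep a nonzero magnetisation $Q$ on average over a cycle. Tomé and de Oliveira [1] located this dynamic transition in the mean field (MF) equation of motion, and found it to be continuous at small amplitudes. The early work is reviewed in [2].

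Acharyya [3] observed, in square lattice simulations and in the MF equation, that the relaxation time $\Gamma$ of $Q$ diverges at the transition. He obtained $\Gamma\sim(T-T_d)^{-1}$ from the linearised MF equation at vanishing amplitude. His simulations also indicated a divergent specific heat.

Later simulations [4], supported by symmetry arguments [5], placed the transition in the equilibrium Ising class. Gallardo et al. [6] derived MF exponents at finite amplitude. Xu, Khodabandehlou and Maes [7] recently analysed the MF relaxation time and heat capacity by Floquet theory, and found the latter finite on the disordered side. These MF results concern one ordinary differential equation, without fluctuations.

Rigorous lattice results are scarcer. Crawford and De Roeck [8] showed that exponential relaxation survives small irreversible perturbations, away from the critical point. Bauerschmidt and Dagallier [9] bounded the near-critical relaxation time of the undriven model polynomially for $d\ge5$, using its Gibbs measure. I know of no proof of a critical exponent for the driven model with finite-range interactions, whose periodic state is not known explicitly.

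Two questions therefore remain. (i) Can the law $\Gamma\sim(T-T_d)^{-1}$ hold exactly on a lattice, with fluctuations and at finite amplitude? (ii) Must the specific heat diverge together with $\Gamma$?

In high dimensions the answers are yes and no, respectively. The proof assumes a bound on the response to one flipped spin, derives from it an equation of motion with short memory, and solves that equation to improve the bound. Such continuity arguments are familiar from the lace expansion [10]. Lemma 2 is a form of the Boltzmann–Gibbs principle [11]. Its strategy of fixing a mean and bounding the fluctuation by a variance inequality is also used in [12].

Section II treats the relaxation, Section III the specific heat, and Section IV gives a summary.

## II. RELAXATION OF THE DYNAMIC ORDER PARAMETER

### A. The model and the results

#### 1. The model

Let $J$ be the uniform probability distribution on $\{x\in\mathbb Z^d:0<\|x\|_\infty\le L\}$. Write $J_{xy}=J(x-y)$ and $M=J*\sigma$. The Hamiltonian is
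$$\mathcal H=-\tfrac12\sum_x\sigma_xM_x-h(t)\sum_x\sigma_x,\qquad \sigma_x=\pm1 .$$
Spins are updated at unit rate by the heat-bath rule at $\beta=1/T$, in a field of amplitude $h_0$ and frequency $\omega$. We measure time in half periods. Then $h(t)=h_0\cos\pi t$, the update rate is $\tau=\pi/\omega$, and the generator is
$$\mathcal L_tf=\tau\sum_y(F_y-\sigma_y)\nabla_yf,\qquad F_y=\tanh\beta(M_y+h(t)).$$
Here $\nabla_yf=\frac12(f|_{\sigma_y=1}-f|_{\sigma_y=-1})$. The evolution $P_{s,t}$ is monotone [13] and invariant under $(\sigma,t)\to(-\sigma,t+1)$.

Let $m^\pm(t)$ be the magnetisation when all spins start at $\pm1$. Following [3], put
$$Q_n=\tfrac12\int_{2n}^{2n+2}m^+(t)\,dt,\qquad \Gamma^{-1}=-\lim_{n\to\infty}n^{-1}\log Q_n .$$

The MF equation $\dot m=\tau[\tanh\beta(m+h)-m]$ has exactly one solution with $m^s(t+1)=-m^s(t)$, since $m(0)\mapsto-m(1)$ is decreasing. Let $\Pi$ be the map of the deviation $w=m-m^s$ over one cycle, and let
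$$\mu(\beta)=\int_0^1\beta\,\mathrm{sech}^2\beta(m^s+h)\,dt,\qquad\text{so that }\Pi'(0)=e^{2\tau(\mu-1)} .$$
We require the MF transition to be continuous and nondegenerate.

**Condition (M).** There is $\beta_0$ such that $\mu<1$ on $[0,\beta_0)$, $\mu(\beta_0)=1$, $\mu'(\beta_0)>0$, and $\Pi'''(0)<0$ at $\beta_0$. For $\beta\le\beta_0$, the only fixed point of $\Pi$ is $0$.

By symmetry $\Pi(w)=-\Pi_{1/2}(-\Pi_{1/2}(w))$, where $\Pi_{1/2}$ is the half-cycle map. Hence
$$\Pi(w)/w-1=(\Pi'(0)-1)(1+O(w))+\tfrac16\Pi'''(0)w^2+O(w^3).$$
Under (M), therefore, MF deviations are $O(n^{-1/2})$ uniformly in $\beta\le\beta_0$, and are of exactly this order at $\beta_0$.

The same expansion shows that (M) is an open condition. It holds at $h_0=0$, and so for all small $h_0$ at every frequency.

It also holds for $h_0\le1/2$ at large $\omega$. There $(\Pi(w)-w)/2\tau$ tends smoothly to the cycle average of $\sinh2\beta w/(\cosh2\beta w+\cosh2\beta h)-w$. For $0<\beta\le1.3$ we have $\cosh2\beta h<2$, so this function is strictly concave for $w>0$, with negative third derivative at $0$. On the same interval the limit of $\mu$ has positive derivative and crosses $1$.

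#### 2. Results

**Theorem 1.** *Assume (M). There is $d_0(h_0,\omega)$ such that, for $d\ge d_0$ and $L\ge L_0(d,h_0,\omega)$, there are $T_d>0$ and $\mathcal A\in(0,\infty)$ with the following properties.*

1. *For $T\ge T_d$ the periodic state is unique. For $T>T_d$, $0<\Gamma<\infty$.*
2. *$(T-T_d)\,\Gamma(T)\to\mathcal A$ as $T\downarrow T_d$.*
3. *At $T=T_d$, $Q_n$ lies between two positive multiples of $n^{-1/2}$.*

*As $L\to\infty$, $T_d\to1/\beta_0$ and $\mathcal A\to\omega/(2\pi\beta_0^2\mu'(\beta_0))$.*

Statements 1–3 hold at fixed $L$. Letting $L\to\infty$ and then $h_0\to0$ gives $\mathcal A=\omega/2\pi$, the value in [3].

### B. Response of the lattice model

#### 1. The working hypothesis

Let $\Delta=m^+-m^-$. Symmetry and monotonicity in the starting time give
$$m^+(t)+m^+(t+1)\le\Delta(t)\le m^+(t)+m^+(t-1).$$
Also $-\tau\Delta\le\dot\Delta\le\tau\beta\Delta$. Hence $Q_n\asymp\Delta(2n)$.

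For a finite set $X$ let $\nabla_X=\prod_{x\in X}\nabla_x$, and let $\sigma^X$ be $\sigma$ flipped on $X$. The rates satisfy
$$|F_y|\le1-c,\qquad0\le\nabla_xF_y\le\beta J_{xy},\qquad|\nabla_XF_y|\le C_{|X|}\prod_{x\in X}J_{xy}.\tag1$$
The product rule $\nabla_x(ff')=f(\sigma^x)\nabla_xf'+f'\nabla_xf$ gives
$$\tau^{-1}\nabla_X\mathcal Lf=\sum_y(F_y(\sigma^X)-\sigma_y)\nabla_y\nabla_Xf-|X|\nabla_Xf+\sum_{y\notin X}\ \sum_{\emptyset\ne Z\subset X}(\nabla_ZF_y)(\sigma^{X\setminus Z})\,\nabla_y\nabla_{X\setminus Z}f.\tag2$$
We regard the points of $X$ as walkers. Terms with $|Z|=1$ are jumps, and terms with $|Z|\ge2$ are mergers.

Define the worst-case response $\bar G_r(x-y)=\sup_{s,\sigma}\nabla_xP_{s,s+r}\sigma_y$. For one walker, (2) is a closed equation with nonnegative rates. Together with the equation for the mean spin, this gives
$$\bar G_{r+s}\le\bar G_r*\bar G_s,\qquad\bar G_r\le e^{-\tau r}\delta_0+\tau\beta\int_0^re^{-\tau(r-s)}J*\bar G_s\,ds.\tag3$$
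In particular $\bar G_r\le e^{\tau r(\beta J-1)}$, which is negligible outside $|x|\le CLr$. Moreover $\Delta(r)\le2\sum_x\bar G_r(x)$ and $\bar G_r(x)\le C\Delta(r)$. So $\Gamma$ exists, and $\Gamma^{-1}=2\gamma_*$ with
$$\gamma_*(\beta)=\sup_{r>0}\Big(-r^{-1}\log\sum_x\bar G_r(x)\Big)\le\tau.\tag4$$
By (4), $\gamma_*$ is lower semicontinuous.

Fix $\beta_1>\beta_0$ with $\mu'>0$ on $[\beta_0,\beta_1]$. Let $\beta_d=1/T_d$ be the first zero of $\gamma_*$, or $\beta_1$ if that is smaller. For $\beta<\beta_d$ there is a unique periodic state. Its magnetisation $u^s_n$ at integer times alternates in sign.

Put $\langle r\rangle=1+r$ and $L_r=L\langle r\rangle^{1/2}$. With $|x|$ the Euclidean norm, define
$$p_r(x)=\frac{e^{-|x|/L_r}}{L_r^{d}(1+|x|/L_r)^{d+1}},\qquad q_r=p_r+\langle r\rangle^{-d/2}\delta_0,\qquad\tilde q_r=e^{-\gamma r}q_r .$$
In Lemmas 1–6 we assume $\beta<\beta_d$, $0\le\gamma\le\tau/4$, and
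$$\bar G_r\le\Lambda\langle r\rangle^\kappa\tilde q_r\quad(r\ge0),\qquad\Delta(n)\le Wn^{-1/2}\quad(n\ge1).\tag5$$
We shall deduce (5) with $\Lambda/2$ and $W/2$.

**Constants.** The parameters are chosen in the order $W,\kappa,d,\Lambda,L$, each sufficiently large.

- $c_0,C_0$ depend only on the drive and, once it is fixed, on $W$. They do not depend on $d$.
- $c$, $C$, $\lesssim$ and $O(\cdot)$ may also depend on $d$. Until the end of the proof of Lemma 3 they may depend on $\Lambda$. They are uniform in $L,\beta,\gamma$ and time.
- $\alpha$ denotes an exponent depending only on $\kappa$, which may grow from line to line. We write $A=d/4-\alpha$, which is as large as we please.

We use $J\lesssim p_0$, $q_r*p_s\lesssim p_{r+s}$, $q_r*q_s\lesssim q_{r+s}$ and
$$\sum_zq_r(x-z)q_s(z-y)p_t(z-z')\lesssim L^{-d}\langle t+r\wedge s\rangle^{-d/2}q_{r+s}(x-y).\tag6$$
To check these, combine the exponential factors by the triangle inequality. Of the two algebraic factors, the smaller is at most a constant times that of $p_{r+s}(x-y)$, as in [14]. Thus $q_r(x-z)q_s(z-y)\lesssim q_{r+s}(x-y)\pi(z)$, where $\pi$ has bounded mass. It consists of a function bounded by $L^{-d}\langle r\wedge s\rangle^{-d/2}$ and two atoms of mass $\langle r\wedge s\rangle^{-d/2}$, which gives (6).

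Over bounded times, all kernels below are $\lesssim q_0$, by expansion in powers of $J$.

#### 2. Several flipped spins

An *$\ell$-walker operator* $\mathcal G$ acts on functions $\psi(X,\sigma)$, $X=(x_1,\dots,x_\ell)$. It has nonnegative flip and jump rates and the form
$$\tau^{-1}\mathcal G\psi=\sum_y\Big[\big(F_y-\sigma_y-2\textstyle\sum_i\sigma_{x_i}\nabla_{x_i}F_y+e_y\big)\nabla_y\psi+e'_y\psi+\sum_i(\nabla_{x_i}F_y+e_{iy})\psi(X^{i\to y})\Big]-\ell\psi .$$
Here $|e_y|+|e'_y|\lesssim\sum_{i\ne j}J_{x_iy}J_{x_jy}$, and $e_{iy}\le C\sum_{j\ne i}J_{x_iy}J_{x_jy}$. The last bound is one-sided, so jumps may be suppressed. Equation (2) without mergers has this form.

Let $U$ be the evolution generated by $\mathcal G$. Write $\|\cdot\|$ for the $L^2$ norm under the law of the process at the relevant time. Put $[f]_\ell(x)=\sum_{X\ni x,\,|X|\le\ell}\sup|\nabla_Xf|$.

**Lemma 1.** *Over a time $r$, and for any law of the process,*
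$$U1_Y(X,\sigma)\lesssim\langle r\rangle^{\ell\kappa}\prod_i\tilde q_r(x_i-y_i)\qquad(\ell\le4),\tag7$$
$$\|U\psi(X,\cdot)\|\lesssim\langle r\rangle^{\ell\kappa}\sum_Y\prod_i\tilde q_r(x_i-y_i)\,\|\psi(Y,\cdot)\|\qquad(\ell\le2),\tag8$$
$$[Pf]_\ell\lesssim\langle r\rangle^\alpha\,\tilde q_r*[f]_\ell\qquad(\ell\le4).\tag9$$
*In (8), $U$ is the evolution of (2) without mergers.*

*Proof.* Let $\Xi(t)\ge1$ be the best constant in (7) for $r\le t$, over all these operators. It is finite, and $\Xi(t+1)\lesssim\Xi(t)$.

Fix the final time $t$ and put $r=t-s$. Let $\psi_i=\nabla_{x_i}P_{s,t}\sigma_{y_i}$, with bound $\bar\psi_i$ from (5). The product $\Psi=\prod_i\psi_i$ equals $1_Y$ at $s=t$. Each factor solves the one-walker equation, so only terms involving two walkers survive:
$$(\partial_s+\mathcal G)\Psi\lesssim\sum_{i\ne j}E_{ij}\prod_{l\ne i,j}\bar\psi_l,$$
$$E_{ij}=\sum_y\Big[(|\nabla_y\psi_i|+J_{x_iy}\bar\psi_i)(|\nabla_y\psi_j|+J_{x_jy}\bar\psi_j)+J_{x_iy}J_{x_jy}\bar\psi_i|_{x_i=y}\,\bar\psi_j\Big].$$
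Duhamel's formula for (2) with two walkers gives
$$|\nabla_y\psi_i|\lesssim\Xi\langle r\rangle^\kappa e^{-\gamma r}\int_0^r\langle r_1\rangle^{2\kappa}\sum_zp_{r_1}(x_i-z)p_{r_1}(y-z)q_{r-r_1}(z-y_i)\,dr_1 .$$
Summing over $y$, we find that $E_{ij}$ is at most $C\Xi^2\langle r\rangle^{2\kappa}e^{-2\gamma r}$ times
$$\iint\langle r_1\rangle^{2\kappa}\langle r_2\rangle^{2\kappa}\sum_{z,z'}q_{r_1}(x_i-z)q_{r-r_1}(z-y_i)\,p_{r_1+r_2}(z-z')\,q_{r_2}(x_j-z')q_{r-r_2}(z'-y_j).$$
Each time is integrated over $[0,r]$, with an extra unit atom at $0$ for the terms containing $J$.

Insert this in $U_{0,t}1_Y=\Psi|_{s=0}+\int_0^tU_{0,s}(\partial_s+\mathcal G)\Psi\,ds$. Bound $U_{0,s}$ by the definition of $\Xi$, sum over $z'$ by (6), and then sum over $z$. Relative to the right side of (7), the integrand is
$$\lesssim\Xi^3L^{-d}\langle r_1+r_2+s\wedge(t-s)\rangle^{8\kappa-d/2}.$$
Its integral is bounded uniformly in $t$, so $\Xi\le\Lambda^4+CL^{-d}\Xi^3$. Induction in unit time steps gives $\Xi\le2\Lambda^4$ for large $L$. This proves (7).

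For (8), write $U\psi(X,\sigma)=\sum_Y\mathbb E_\sigma[\Omega(X,Y)\psi(Y,\sigma(t))]$, with the expectation over the true dynamics. The weight $\Omega\ge0$ is a sum over walker paths. Each path carries $e^{-\ell\tau r}$, its jump rates, and the likelihood ratio $(1+\varsigma F_y(\sigma^X))/(1+\varsigma F_y)$ for each update of a site $y$ with outcome $\varsigma$.

Now take two copies of the walkers, which shift $F_y$ by $\epsilon_1$ and $\epsilon_2$. The identity
$$\frac{(1+\varsigma F_y+\varsigma\epsilon_1)(1+\varsigma F_y+\varsigma\epsilon_2)}{1+\varsigma F_y}=1+\varsigma(F_y+\epsilon_1+\epsilon_2)+\frac{\epsilon_1\epsilon_2}{1+\varsigma F_y}$$
shows that $\mathbb E_\sigma\Omega^2$ is a kernel of a $2\ell$-walker evolution. So (8) follows from (7) and the Cauchy–Schwarz inequality.

Finally, (9) follows by induction on $\ell$ from Duhamel's formula for (2), since mergers lower the number of walkers. ∎

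#### 3. The inverse response

To steer the mean spins we introduce an auxiliary *forcing* $b_n(x)$. It adds $b_n(x)/(\tau\tau_0)$ to $F_x$ during $[n-\tau_0,n]$. The derivative of $\mathbb Ef(\sigma(n))$ with respect to $b_n(x)$ is
$$\mathcal S_nf(x)=\tau_0^{-1}\int_{n-\tau_0}^n\mathbb E\nabla_xP_{s,n}f\,ds .$$
The matrix $S_n(y,x)=\mathcal S_n\sigma_y(x)$ equals $1+O(\tau_0q_0)$. We fix $\tau_0(d)$ so small that $|S_n^{-1}|\lesssim q_0$.

Let $R$ be large. A process is *admissible* if it is built as follows.

- It begins in a periodic state whose dynamics obeys (5).
- It may be *reset* at time $0$: each spin independently takes a prescribed value with probability $\theta$.
- In a later window of length at most $2R$, it has a forcing and a change of $\beta$, both bounded by $R^{-N}$.

In the window (1) persists, and the one-walker operator changes by $O(R^{-N})(\sum_y|\nabla_y\psi|+J*\psi)$. By (9), each term of the Duhamel series gains a factor $CR^{\alpha-N}$. For $N=N(\kappa)$ large, the first bound in (5) thus holds in the window with $2\Lambda$. By (3) it holds for the whole dynamics, without the reset, with exponent $2\kappa$. Hence Lemma 1 applies.

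For an admissible process, the standard deviation of $f$ satisfies
$$\mathrm{sd}(f)\lesssim\sup_{r\ge0}\langle r\rangle^\alpha\big\|q_r*\|\nabla_\cdot f\|\big\|_{\ell^2}.\tag{10}$$
Indeed, the martingale $P_{s,t}f(\sigma(s))$ contributes at most $4\tau\int\sum_x\|\nabla_xP_{s,t}f\|^2ds$ to the variance. The reset contributes at most $C\sum_x\|\nabla_xP_{0,t}f\|^2$, by the Efron–Stein inequality, and does not increase the norms of gradients. The remote past contributes nothing, by ergodicity. Now apply (8).

**Lemma 2.** *Consider an admissible process, an integer time $n$ and a function $f$. There are deterministic fields $k_j$, $j\le n$ (with $j\ge1$ after a reset), such that the mean of $f(\sigma(n))-\sum_jk_j\cdot\sigma(j)$ has zero derivative with respect to every $b_j$. Let $\varphi_s$ be the expectation of $f(\sigma(n))-\sum_{j>s}k_j\cdot\sigma(j)$ given $\sigma(s)$. Then*
$$\|\nabla_x\varphi_s\|\lesssim\langle n-s\rangle^{-A}(\tilde q_{n-s}*[f]_2)(x),$$
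*and $|k_j(x)|$ obeys the same bound with $s=j$.*

*Proof.* Work backwards in time, setting $k_j=(S_j^{\mathsf T})^{-1}\mathcal S_j\varphi_j$. Let $\nu_j(x)=\|\nabla_x\varphi_j-k_j(x)\|$.

Split $\varphi_j$ into a linear function of the spins and a part $\varphi^c$ with $\mathbb E\nabla\varphi^c=0$. The linear part is removed exactly by $k_j$. By (8), $|\mathcal S_j\varphi^c|\lesssim q_0*\|\nabla\varphi^c\|$. Therefore
$$\nu_j\lesssim q_0*\mathrm{sd}(\nabla\varphi_j).$$
For $j-1\le s<j$ we also have $\|\nabla\varphi_s\|\lesssim q_0*\nu_j$.

Linear subtractions do not change second derivatives. So (2) and (8) give
$$\|\nabla_y\nabla_x\varphi_j\|\lesssim\langle n-j\rangle^\alpha\sum_{x',y'}\tilde q_{n-j}(x-x')q_{n-j}(y-y')\sup|\nabla_{x'}\nabla_{y'}f|+\sum_{i>j}\langle i-j\rangle^\alpha\sum_z\tilde q_{i-j}(x-z)p_{i-j}(y-z)\nu_i(z).$$
Apply (10) in the variable $y$. The norm on its right side is $\lesssim\langle r\rangle^{-A}$ for $q_r$, and $\lesssim L^{-d/2}\langle r\rangle^{-A}$ for $p_r$. Thus
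$$\nu_j\lesssim\langle n-j\rangle^{-A}\tilde q_{n-j}*[f]_2+L^{-d/2}\sum_{i>j}\langle i-j\rangle^{-A}\tilde q_{i-j}*\nu_i .$$
The kernel $\langle r\rangle^{-A}\tilde q_r$ dominates its own space-time convolution up to a constant. For large $L$, iteration gives the bound for $\nu_j$, and hence for $\nabla\varphi_s$ and $k_j$. ∎

Write $u_n=\mathbb E\sigma(n)$, and apply the lemma to $f=P_{n-1,n}\sigma_y$ at time $n-1$. It gives $du_n=S_n\,db_n+\sum_{j<n}k_j\,du_j$. The inverse of the response matrix $\partial u/\partial b$ therefore satisfies
$$db_n=\sum_{j\le n}K(n,j)\,du_j,\qquad|K(n,j)|\lesssim\langle n-j\rangle^{-A}\tilde q_{n-j}.\tag{11}$$
So the inverse response has short memory, even when the response itself decays slowly.

For a start from a fixed configuration, let $v_n(y)=\nabla_0P_{0,n}\sigma_y$. Then $v_n-\sum_{j<n}k_jv_j=\nabla_0\varphi_0$, so
$$\Big|\sum_{j=1}^nK(n,j)v_j\Big|\lesssim n^{-A}\tilde q_n.\tag{12}$$

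### C. Equation of motion with fluctuations

Consider the lattice MF equation $\dot u_x=\tau[\tanh\beta'((J*u)_x+h)-u_x]$, with forcing added as above. Let $\Phi^{\rm MF}(w,\beta')$ be the forcing $b_n$ that takes $m^s(n-1)+w_{n-1}$ to $m^s(n)+w_n$, where $m^s$ belongs to $\beta$. At $\beta'=\beta$ the half-period symmetry makes its Taylor series begin
$$Kw+\tfrac12(-1)^nB_2(w,w)+\tfrac16B_3(w,w,w),\tag{13}$$
with forms independent of $n$. Here $Kw=S^{-1}(w_n-e^{\tau(\mu J-1)}w_{n-1})$, where $S=1+O(\tau_0)$ is the MF value of $S_n$. These forms are convergent series built from $J$, so their kernels have mass at most $C_0$.

Put $a=4\kappa+20$. The *norm* of a causal form is the least constant $c$ such that its kernel in the last argument, at lag $r$, is bounded by $c\langle r\rangle^{-a}\tilde q_r$ whenever the other arguments are bounded by $1$.

**Lemma 3.** *There are causal symmetric forms $K,B_2,B_3$, invariant under space and time translations, with the following properties. The form $K$ is the inverse response of the periodic state.*

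*(a) Each form equals its MF value plus a sum over $R=1,2,4,\dots$ of terms with lags at most $R$ and norm at most $\eta R^{-a}$. Here $\eta\to0$ as $L\to\infty$.*

*(b) Start from any configuration. Put $w_n=u_n-u_n^s$, and $w_n=v_n=0$ for $n\le0$. Then, with constants independent of $\Lambda$,*
$$Kw+\tfrac12(-1)^nB_2(w,w)+\tfrac16B_3(w,w,w)=O(n^{-5/3}),\tag{14}$$
$$\big|Kv+(-1)^nB_2(w,v)+\tfrac12B_3(w,w,v)\big|\lesssim n^{-7/6}\sum_r\langle r\rangle^{-a}\tilde q_r*|v_{n-r}|+n^{-a}\tilde q_n.\tag{15}$$

*Proof. Step 1: steering.* Consider the window $(n-R,n]$. A derivative with respect to the forcing or the temperature inserts an operator $\sum_y(\partial F_y)\nabla_y$ at an intermediate time. This operator maps $f$ to a function with $[\cdot]_\ell\lesssim q_0*[f]_{\ell+1}$. By (9), the first three derivatives of $\partial u_i/\partial b_j$ are therefore $\lesssim R^\alpha\tilde q_{i-j}$.

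The inverse matrix is bounded by (11). Take $N>\alpha$. By the inverse function theorem in $\ell^\infty$, any target within $R^{-2N}$ of the unforced means is reached by a unique small forcing. The size of that forcing is at most $C$ times the distance.

In particular, start in the periodic state and run the window at $\beta'$, with target $u^s+w$. Assume $\sup|w|+|\beta'-\beta|\le R^{-3N}$. Let $\Phi_R(w,\beta')$ be the last forcing $b_n$. Its $w$-derivative $\Phi_R'$ is the row $K(n,\cdot)$ of this process, restricted to the window. The first three derivatives of $\Phi'_R$ have norm $\lesssim R^\alpha$.

*Step 2: the past acts only through the means.* Take a family of admissible processes, $0\le\theta\le1$, which differ only before the window. Suppose that
$$|\partial_\theta\mathbb Ef(\sigma(n-R))|\le\Theta\sum_x\|\nabla_xf\|\quad\text{for all }f.\tag{16}$$
Steer them all to the same target by forcings $b^\theta$. We claim that
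$$b_n^\theta\text{ and }K^\theta(n,\cdot)\text{ vary by }\lesssim(1+\Theta)R^{-A}.\tag{17}$$

Let $i\ge n-R/2-1$, and apply Lemma 2 to $f(\sigma(i))$, subtracting only within the window. The subtracted means do not depend on $\theta$, and the remainder does not respond to $b$. Hence only (16), applied to $\varphi_{n-R}$, contributes:
$$\Big|\frac d{d\theta}\mathbb Ef(\sigma(i))\Big|\lesssim\Theta R^{-A}\sum_x[f]_2(x).$$
Taking $f=P_{i,i+1}\sigma_y$, and using that $u_{i+1}$ is fixed, gives $|db_{i+1}/d\theta|\lesssim\Theta R^{-A}$.

In the second half of the window, $\partial u_i(y)/\partial b_j(x)$ is the mean of a function $f$ of $\sigma(j-1)$. By (9), both $\sum[f]_2$ and the derivative of $f$ with respect to $b$ are $\lesssim R^\alpha\tilde q_{i-j}(x-y)$. So this block of the response matrix has $\theta$-derivative $\lesssim\Theta R^{-A}\tilde q_{i-j}$, and by (11) so does its inverse. Lags beyond $R/2$ have norm $\lesssim R^{-A}$ by (11). This proves (17).

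*Step 3: the limit of long windows.* Take the process defining $\Phi_{2R}$. Multiply its forcing and its change of $\beta$ in $(n-2R,n-R]$ by $\theta$. By (8), (16) holds with $\Theta\lesssim R^{\alpha-3N}$, and the target remains within reach. The endpoints of the family give $\Phi_R$ and $\Phi_{2R}$. So $\Phi_{2R}-\Phi_R$ and $\Phi'_{2R}-\Phi'_R$ are $O(R^{-A})$.

Apply Taylor's formula on a ball of radius $R^{-A/3}$, with the bounds of Step 1. The coefficients of $\Phi'_{2R}-\Phi'_R$ up to second order are then $O(R^{-A/4})$, and so is $\partial_{\beta'}(\Phi_{2R}-\Phi_R)$. These coefficients therefore converge along dyadic $R$, uniformly in $\beta$ and $L$. We define $K,B_2,B_3$ by their limits, as in (13).

*Step 4: bounded times.* By (10), $\mathrm{sd}(M_x)\lesssim L^{-d/2}$. Over bounded times the means thus obey the lattice MF equation up to $o(1)$ as $L\to\infty$. In particular $u^s\to m^s$.

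The mean response obeys
$$\partial_t\mathbb E\Omega(x,y)=\tau\sum_z\mathbb E[\Omega(x,z)\nabla_zF_y]-\tau\mathbb E\Omega(x,y).$$
Here $\nabla_zF_y$ differs from its MF value by $o(1)J_{zy}$ in $L^2$, and $\|\Omega\|\lesssim q_0$. So the response equals its MF value up to $o(1)q_0$.

Hence $\Phi_R$ and $\Phi_R'$ tend to their MF values at fixed $R$. Their Taylor coefficients do so too, by the derivative bounds. Together with Step 3 this proves (a).

*Step 5: actual trajectories.* Reset the periodic state towards the given configuration with probability $\theta$. By (8), (16) holds with $\Theta\lesssim n^\alpha$. Choose a dyadic $R\asymp n^\vartheta$, with $\vartheta(\kappa)$ so small that $3N\vartheta<1/2$ and the bound $R^\alpha$ of Step 1 is $O(n^{1/4})$.

By monotonicity and (5), all the unforced means in the window lie within $O(n^{-1/2})$ of $u^s$. So Step 2 applies, with the actual trajectory as target. At $\theta=1$ the forcing is zero. For large $d$ we obtain $\Phi_R(w)=O(n^{-2})$ and $K(n,\cdot)-\Phi'_R(w)=O(n^{-2})$.

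The Taylor remainders of $\Phi_R$ and $\Phi'_R$ are $O(n^{-7/4})$ and $O(n^{-5/4})$. Replacing the coefficients by their limits costs $O(n^{-2})$. With (12), this proves (14) and (15), with constant $1$, for $n\ge n_1(\Lambda)$.

For $n<n_1(\Lambda)$, take $L$ large and use Step 4. The left sides are then MF Taylor remainders plus $o(1)$, and these do not involve $\Lambda$. For the first few $n$, before $w$ is small, the left sides are simply bounded, again independently of $\Lambda$. ∎

### D. Solution of the equation of motion

From now on the constants are independent of $\Lambda$. We write $Df_n=f_n-f_{n-1}$.

#### 1. The linear part

*Tilt* all kernels by multiplying those of lag $r$ by $e^{\gamma r}$. Let $G=K^{-1}$ and $\varepsilon=\sum_{r,x}K_r(x)$. For $\lambda\in\mathbb R^d$ define
$$\|f\|_1=\sum_x|f(x)|e^{\lambda\cdot x},\qquad\|f\|_2=L^{d/2}\big\|e^{\lambda\cdot x}J*|f|\big\|_{\ell^2}.$$
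These norms satisfy $\|f*f'\|_i\le\|f\|_1\|f'\|_i$ for $i=1,2$.

**Lemma 4.** *We have $\varepsilon\ge0$. For $j=0,1$ and $|\lambda|\le1/(4L_r)$,*
$$\|D^jG_r\|_1+\langle r\rangle^{d/4}\|D^jG_r\|_2\lesssim\langle r\rangle^{-j}e^{-c\varepsilon r}+\langle r\rangle^{-5}.$$
*If also $|\lambda|L\le c$, then $\|G_r\|_1\le C_0$.*

*Proof.* Since $G$ is a response, $0\le G_r\lesssim\Lambda\langle r\rangle^\kappa q_r$. The generating functions of the masses of $G$ and $K$ are reciprocal on $(0,1)$, so $\varepsilon\ge0$. By Lemma 3(a),
$$e^{\gamma+\tau(\mu-1)}\le1+O(\eta).\tag{18}$$
For bounded $r$ the claims follow from the MF values.

For large $r$, delete from $K$ the lags beyond $\rho=\sqrt r$. Each term of the resulting Neumann series gains a factor $C\eta\Lambda r^{\kappa+2-a/2}$. So, for large $L$, each $G_i$ with $i\le r$ changes by at most $r^{-8}q_i$.

Let $\hat K(z,\xi)=\sum_{i\le\rho,\,x}K_i(x)z^ie^{\mathrm i\xi\cdot x/L}$, for $|z|\le1+4/\rho$ and $|\mathrm{Im}\,\xi|\le\frac12\langle r\rangle^{-1/2}$. Together with four derivatives,
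$$\hat K=\hat S^{-1}\big(1-ze^{\gamma+\tau(\mu\hat J-1)}\big)+O(\eta).$$
For $\xi\in[-\pi L,\pi L]^d$ we have $1-\hat J\ge c\min(|\xi|^2,1)$.

Put $\Upsilon=\varepsilon+|\mathrm{Re}\,\xi|^2$. If $\Upsilon$ exceeds a small constant, then $|\hat K|\ge c$ on the whole disc. Otherwise $\partial_z\hat K$ is close to $-1$, and lattice symmetry gives
$$\hat K(1,\xi)=\varepsilon+\mathcal D\,\xi\cdot\xi+O(|\xi|^4+r^{-2}),\qquad c_0\le\mathcal D\le C_0 .$$
There is then at most one zero $z_\xi$ in the disc, and it satisfies
$$|z_\xi|\ge1+c\Upsilon-C/r,\qquad|z_\xi-1|\lesssim\Upsilon+1/r .$$

The Fourier transform of $D^jG_r$ is the coefficient of $z^r$ in $(1-z)^j/\hat K$. Move the Cauchy contour to radius $1+1/\rho$ or $1+3/\rho$, whichever is farther from the zero. On that contour $|\hat K|\ge c/\rho$. The residue is $\lesssim r^{-j}e^{-cr\Upsilon}$, so its $L^2$ norm in the wave vector $\xi/L$ is $\lesssim L^{-d/2}r^{-j-d/4}e^{-c\varepsilon r}$.

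On the contour, subtract $1/K^0(z)$, where $K^0$ is the $x=0$ part of $\hat K$. It is close to $1-e^{\gamma-\tau}z$ and has no zero in the disc, so it contributes $O(e^{-c\rho})\delta_0$. The difference contains the factor $\hat K-K^0$, and so has $L^2$ norm $\lesssim L^{-d/2}e^{-c\rho}$.

Plancherel's theorem now gives weighted $\ell^2$ bounds for all $|\lambda|\le1/(2L_r)$. The Cauchy–Schwarz inequality, using half of this weight, gives the $\ell^1$ bound.

Finally, positivity makes $\|G_r\|_1$ equal to the transform at $\xi=-\mathrm iL\lambda$. There $z_\xi\ge1-C_0/r$, so the residue is at most $C_0$. ∎

The quadratic term in (14) alternates in sign and can be removed by averaging. Let $V=(\sum_r(-1)^rK_r)^{-1}$. By (18), $1+e^{\gamma+\tau(\mu z-1)}$ has no zero near the closed unit disc. So the MF value of $V$ is a power series in $J$, and a Neumann series shows that $V$ has mass at most $C_0$. Summation by parts gives
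$$K\big((-1)^nVf\big)=(-1)^n(f+K^\flat Df),\qquad K^\flat_j=-\sum_{r>j}(-1)^rK_rV.\tag{19}$$

#### 2. Decay of the magnetisation

Here we take $\gamma=0$.

**Lemma 5.** *For a suitable $W$ depending only on the drive, $\Delta(n)\le\frac12Wn^{-1/2}$. For every initial configuration,*
$$Dw_n=-(-1)^nVB_2(w,w)+O(n^{-4/3}).\tag{20}$$

*Proof.* Let $\hat w=w+\frac12(-1)^nVB_2(w,w)$. Since $|w_n|\le Wn^{-1/2}$, we have $Dw=D\hat w+O(1/n)$. By (14) and (19), in the supremum norm,
$$|K\hat w|_n\lesssim n^{-3/2}+n^{-1/2}\max_{n/2\le j\le n}|D\hat w_j| .$$
Multiply $\hat w$ by a cutoff which rises linearly from $0$ at time $n/2$ to $1$ at time $3n/4$. Its commutator with $K$ contributes $O(n^{-3/2})$. Applying $DG$ and Lemma 4,
$$|D\hat w_n|\lesssim\log n\,\Big(n^{-3/2}+n^{-1/2}\max_{n/4\le j\le n}|D\hat w_j|\Big).$$
Two iterations, starting from $O(n^{-1/2})$, give $D\hat w=O(n^{-3/2}\log^2n)$. This proves (20).

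For the two uniform starts all fields are scalars. By (20), $\bar w_n=(w_n+w_{n-1})/2$ satisfies $D\bar w=O(n^{-4/3})$. Average (14) over the times $n$ and $n-1$. The quadratic term becomes $\frac12(-1)^nB_2(\bar w,Dw)$. Inserting (20) gives
$$K\bar w+g\bar w_n^3=O(n^{-5/3}),\qquad g=\tfrac16B_3(1,1,1)-\tfrac12B_2(1,(-1)^r)\,VB_2(1,1),$$
where $r$ is the lag.

Put $K_*=-\sum_rrK_r$ and $y_n=-K_*^{-1}\sum_j\big(\sum_{r>j}K_r\big)\bar w_{n-j}$. Then $c_0\le K_*\le C_0$ and $y_n=\bar w_n+O(n^{-4/3})$. Summation by parts gives
$$K_*Dy_n+\varepsilon y_n+gy_n^3=O(n^{-5/3}+\varepsilon n^{-4/3}).\tag{21}$$

The same calculation applies to the MF equation. Comparing its decay at $\beta_0$ with (21) gives $g/K_*=-\Pi'''(0)/12>0$ there. By (18), $\beta\le\beta_0+O(\eta)$. So either $g\ge c_0$, when $\beta$ is near $\beta_0$, or $\varepsilon\ge c_0$. In both cases $\frac12\varepsilon y+gy^3\ge c_0y^3$ for small $y\ge0$.

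Thus, for $W$ large in terms of the drive alone, $\frac15Wn^{-1/2}$ is a supersolution of (21) for $n\ge n_0(d)$. Its negative is a subsolution. Comparison is valid because $K_*y+\varepsilon y+gy^3$ increases for small $y$.

Up to time $n_0$ the trajectories are within $o(1)$ of MF trajectories, which obey these bounds with room to spare when $W$ is large. Since $w_n=y_n+O(1/n)$, adding the bounds for the two starts proves the claim. ∎

#### 3. Response in an arbitrary configuration

**Lemma 6.** *For a suitable $\kappa$ depending only on the drive, $\bar G_r\le C\langle r\rangle^\kappa\tilde q_r$, with $C$ independent of $\Lambda$.*

*Proof.* Fix a large integer $t$ and $|\lambda|\le1/(4L_t)$. Tilt the kernels, and multiply $v_n$ by $e^{\gamma n}$. Discard lags beyond $t$, also in the definition of $V$. This does not affect the equation at times $n\le t$. All norms below are taken after the pointwise supremum over initial configurations.

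Put $\hat v=v+(-1)^nVB_2(w,v)$ and $\zeta=K\hat v$, so that $\hat v=G\zeta$. By (15) and (19),
$$\zeta=(-1)^nK^\flat DB_2(w,v)-\tfrac12B_3(w,w,v)+\text{the error in (15)}.$$
Let $I_n=\max_{j\le n}\|v_j\|_1$ and $H_n=\max_{j\le n}j\|\zeta_j\|_1$. For large $n$ we have the following bounds.

- $|w_n|\le Wn^{-1/2}$, and $|Dw_n|\le C_0/n$ by (20).
- $\|Dv_n\|_1\le\|D\hat v_n\|_1+C_0n^{-1/2}I_n$.
- $\|D\hat v_n\|_1\lesssim H_n\,n^{-1}\log n$, by Lemma 4.
- Lags beyond $\sqrt n$ contribute $O(n^{-2})I_n$, by Lemma 3(a).

The product rule for $DB_2(w,v)$ therefore gives
$$n\|\zeta_n\|_1\le C_0I_n+C\big(1+n^{-1/6}I_n+n^{-1/2}\log n\,H_n\big).$$
Hence $H_n\le C_0I_n+C$. Since $\|G_r\|_1\le C_0$, we also have $I_n\le C+C_0\sum_{j\le n}H_j/j$. Gronwall's inequality now yields
$$I_n+H_n\lesssim n^{\kappa_0}.$$
The exponent $\kappa_0$ is built from constants $C_0$ only, so it does not depend on $d$.

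Next let $I'_n=\max_{j\le n}j^{d/4}\|v_j\|_2$ and $H'_n=\max_{j\le n}j^{1+d/4}\|\zeta_j\|_2$. In each convolution, put the norm $\|\cdot\|_2$ on the factor of longest duration. The same estimates give $H'_n\lesssim I'_n+n^{\kappa_0}$.

Split $\hat v_n=\sum_jG_{n-j}\zeta_j$ at $j=(1-\chi)n$, with $\chi<1/2$. This gives
$$I'_n\lesssim\chi H'_n+\chi^{-d/4}n^{\kappa_0}\log(2n).$$
For a small fixed $\chi$ we conclude that $I'_n\lesssim n^{\kappa_0+1}$.

For large $r$ take $t=\lfloor(r-1)/25\rfloor$. Divide the time interval into 25 blocks of length $t$, starting at integer times, and two bounded pieces. Use submultiplicativity as in (3), with $\|\cdot\|_2$ on two blocks and $\|\cdot\|_1$ on the rest. Optimising over $\lambda$,
$$e^{\gamma r}J*J*\bar G_r(x)\lesssim L_r^{-d}\,r^{25(\kappa_0+1)}e^{-6|x|/(5L_r)}\lesssim r^\kappa p_r(x),\qquad\kappa=25(\kappa_0+1).$$
Iterating the second inequality of (3) twice removes the two factors $J$. Bounded $r$ is covered by $\bar G_r\le e^{\tau r(\beta J-1)}$. ∎

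#### 4. Proof of Theorem 1

*Removing the hypothesis.* Choose $\Lambda$ larger than twice the constant of Lemma 6, and large enough that (5) holds at $\beta=\gamma=0$. Consider the connected set where $\beta<\beta_d$ and $0\le\gamma<\min(\gamma_*(\beta),\tau/4)$.

On this set the best constants in (5) are continuous. Indeed, by (3) and (4), $\sum_x\bar G_r(x)$ decays locally uniformly at a rate larger than $\gamma$. For $|x|\le CL\langle r\rangle$, $1/q_r(x)$ grows only as $e^{O(\sqrt r)}$. For larger $|x|$, $\bar G_r(x)\le e^{-3|x|/L}$. So the suprema defining the constants are determined on compact sets.

By Lemmas 5 and 6, whenever the best constants are at most $(\Lambda,W)$ they are at most $(\Lambda/2,W/2)$. Hence (5) holds on the whole set, and by continuity on its closure. This proves statement 1 and the upper bound in statement 3.

By (18), $\beta_d\le\beta_0+O(\eta)<\beta_1$, so $\gamma_*(\beta_d)=0$. Moreover $\gamma_*(\beta)\to0$ as $\beta\uparrow\beta_d$. Otherwise (5) would hold at $\beta_d$ with some $\gamma>0$.

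*An equation for the rate.* Take $\beta$ near $\beta_d$ and $\gamma=\gamma_*(\beta)$. Suppose that the tilted $\varepsilon$ is positive. Then Lemma 4 with $\lambda=0$ gives $\|G_r\|_1=O(r^{-5})$ at this $\beta$.

By (15), a bound $O(n^s)$ on the tilted $\|v_n\|_1$ then improves to $O(n^{s-1/2}+n^{-2})$. Repeating this, $e^{\gamma_*r}\sum_x\bar G_r(x)\to0$, which contradicts (4). In terms of the untilted kernel, therefore,
$$\sum_{r,x}K_r(x)e^{\gamma_*r}=0.$$
From here on $\varepsilon$ is untilted. Since $\sum r^2|K_r(x)|e^{\gamma_*r}$ is bounded,
$$\varepsilon(\beta)=K_*\gamma_*+O(\gamma_*^2).\tag{22}$$
In particular $\varepsilon\to0$ as $\beta\uparrow\beta_d$. Lemma 3(a) and (M) then give $\beta_d\to\beta_0$ as $L\to\infty$.

*Dependence on temperature.* Fix $\beta<\beta_d$ and let $\beta'\to\beta$. In Step 2 of Lemma 3, run the window at $\beta'$ and the whole past at $\beta+\theta(\beta'-\beta)$. Take the target $u^s(\beta')=u^s(\beta)+w$.

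By (8) with a small $\gamma>0$, both $\Theta$ and $w$ are at most a $\beta$-dependent multiple of $|\beta'-\beta|$. Choose $R\asymp|\beta'-\beta|^{-\vartheta}$. By (17), both $\Phi_R(w,\beta')$ and $K(\beta')-\Phi_R'(w,\beta')$ are $o(|\beta'-\beta|)$.

Since $w$ alternates, $Kw=V^{-1}w$. Taylor expansion gives
$$\partial_\beta u^s=-V\Phi_\beta,\qquad\partial_\beta K=\Phi'_\beta+(-1)^nB_2(\partial_\beta u^s,\cdot).\tag{23}$$
Here $\Phi_\beta$ and $\Phi'_\beta$ are the limits of $\partial_{\beta'}\Phi_R$ and $\partial_{\beta'}\Phi_R'$ from Step 3. By Step 4, the right sides tend to their MF values as $L\to\infty$.

The periodic state is unique, hence weakly continuous, on $[0,\beta_d]$. At fixed $R$ the coefficients of $\Phi_R$, on spatially constant arguments, therefore extend continuously to $\beta_d$. So do their uniform limits. Thus $\varepsilon$ is $C^1$ on $[0,\beta_d]$.

The MF values are $\varepsilon=(1-e^{\tau(\mu-1)})/\hat S(0)$ and $K_*=e^{\tau(\mu-1)}/\hat S(0)$. Hence
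$$-\varepsilon'(\beta_d)/K_*(\beta_d)\to\tau\mu'(\beta_0)>0\qquad(L\to\infty).$$
With (22) and $\Gamma=1/(2\gamma_*)$, this proves statement 2, with
$$\mathcal A=\frac{K_*(\beta_d)}{2\beta_d^2\,|\varepsilon'(\beta_d)|}.$$
It also gives the stated limit of $\mathcal A$.

*Decay at the transition.* For small $c_0$, the sequence $c_0n^{-1/2}$ is a subsolution of (21) on $n_0\le n\le c_0/\varepsilon$, where $n_0=n_0(d)$. For large $L$ and $\beta$ near $\beta_d$, it lies below the all-plus solution at time $n_0$, by the MF decay at $\beta_0$. So $\Delta(n)\ge cn^{-1/2}$ on this range. Letting $\beta\uparrow\beta_d$ completes statement 3. ∎

## III. SPECIFIC HEAT NEAR THE TRANSITION POINT

As in [3], consider the cycle-averaged energies per spin in the periodic state,
$$E_{\rm coop}=-\tfrac14\int_0^2\mathbb E[\sigma_0M_0]\,dt,\qquad E_{\rm tot}=E_{\rm coop}-\tfrac12\int_0^2h(t)\,\mathbb E\sigma_0\,dt .$$
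The specific heats are $C_{\rm coop}=dE_{\rm coop}/dT$ and $C_{\rm tot}=dE_{\rm tot}/dT$.

### A. Results

**Theorem 2.** *Under the assumptions of Theorem 1, $C_{\rm coop}$ and $C_{\rm tot}$ are bounded on $T>T_d$, uniformly in $L$. Both have finite limits as $T\downarrow T_d$.*

*Proof.* Either energy is $E=\mathbb Ef(\sigma(0))$, where $f$ is a time average of $P_{0,t}$ applied to local functions. By (9), $\sum_x[f]_2(x)$ and $\sup|\partial_\beta f|$ are bounded.

Apply Lemma 2 with $n=0$, subtracting over the times $-R<j\le0$. Differentiate in $\beta$ with the $k_j$ held fixed, and let $R\to\infty$. For $\beta<\beta_d$ the boundary term vanishes, by (16) and the decay of $\nabla\varphi_{-R}$. We obtain
$$\frac{dE}{d\beta}=\mathbb E\,\partial_\beta f+\sum_{j\le0}k_j\cdot\partial_\beta u_j^s+\tau\int_{-\infty}^0\sum_x\mathbb E[\partial_\beta F_x\,\nabla_x\varphi_s]\,ds .$$
By (23), $\partial_\beta u^s$ is bounded. By Lemma 2, the summand and the integrand are $O(\langle|j|\rangle^{-A})$ and $O(\langle|s|\rangle^{-A})$, uniformly in $\beta$ and $L$. Each extends continuously to $\beta_d$. Dominated convergence finishes the proof. ∎

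The slow mode does not enter because a change of temperature shifts the magnetisation by an amount that alternates between half cycles. This shift is governed by $V$, which stays bounded at the transition, and not by $1/\varepsilon$.

## IV. SUMMARY

For a finite-range kinetic Ising model in high dimensions, driven at fixed amplitude and frequency, exponential relaxation ends at a positive temperature $T_d$. The relaxation time diverges there as $\mathcal A/(T-T_d)$. The law obtained in [3] from a linearised MF equation at vanishing amplitude is thus exact in this setting, with a shifted $T_d$ and prefactor. At $T_d$ the order parameter decays as $n^{-1/2}$. Both specific heats stay finite as $T\downarrow T_d$, so the divergence seen in two dimensions is not a necessary companion of critical slowing down.

The results concern the disordered side and the transition point. Order below $T_d$ is not proved here. The threshold $d_0$ is not optimised, and lies far above the expected upper critical dimension four. The range $L$ is chosen after the drive. The exponents of the square lattice model are not determined by this method.
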